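\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\C{\mathbb C}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\KK{\mathbb K}
\def\g{\mathfrak g}\def\kk{\mathfrak k}\def\p{\mathfrak p}\def\m{\mathfrak m}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cK{\mathcal K}
\def\cO{\mathcal O}\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cW{\mathcal W}\def\cY{\mathcal Y}
\def\bi{\mathbf i}\def\bj{\mathbf j}\def\vac{\mathbf 1}
\def\la{\lambda}\def\al{\alpha}\def\om{\omega}\def\Om{\Omega}
\def\bt{\boxtimes}\def\ot{\otimes}\def\ul{\underline}
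\def\Hom{\mathrm{Hom}}\def\Ext{\mathrm{Ext}}\def\Rep{\mathrm{Rep}}
\def\Id{\mathrm{Id}}\def\Tr{\mathrm{Tr}}\def\St{\mathrm{St}}
\def\ch{\operatorname{ch}}\def\val{\operatorname{val}}

\begin{document}

\title[Quantum symmetric pairs at roots of unity]{A Kazhdan--Lusztig correspondence for quantum symmetric pairs at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the fixed subgroup of an involution $\theta$ of a simply connected simple group $G$. Let $\zeta$ be a root of unity of odd order $\ell>h+12$, prime to $3$ in type $G_2$. We prove that the integrable modules over the $\imath$quantum group of $(G,K)$ with divided powers at $\zeta$ form a category equivalent to the Kazhdan--Lusztig category of the $\theta$-twisted affine Lie algebra at a negative rational level. Hence the simple modules are indexed by the dominant weights of $K$, and their dimensions and decomposition numbers are given by Lusztig's formula for $K$. After a deformation of the level, a recognition theorem for integral forms of a module category reduces the proof to the braiding of the fundamental modules around the twisted point, which is computed on bottom degrees.
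\end{abstract}

\maketitle

\section{Introduction}

Affine Lie algebras govern the representations of quantum groups at roots of unity. Kazhdan and Lusztig identified these representations with modules over an affine Lie algebra at negative level \cite{KL,Lus94}. Together with the work of Kashiwara and Tanisaki \cite{KT}, this proved Lusztig's character formula. Semisimple versions are due to Finkelberg at positive integral levels \cite{Fin96}, and to Liu and Wang at admissible levels \cite{LW26a,LW26b}.

Letzter attached to each symmetric pair $(\g,\kk)$ a coideal subalgebra of $U_q(\g)$ that deforms $U(\kk)$ \cite{Let99,Kol14}. It is called an $\imath$quantum group, and much of the theory of quantum groups has been extended to it \cite{BW18,BK19,Wan22}. At roots of unity, Bao and Sale constructed a Frobenius morphism \cite{BSa21}, and Bao and Song studied integral coordinate rings \cite{BSo22,BSo24}. Song and Zhang studied De Concini--Kac forms and quantum symmetric spaces \cite{SZ26a,SZ26b}. For the quasi-split pairs of type AIII, the associated Schur algebras reduce to those of type $A$ under a condition on the parameters \cite{LNX22}. For general pairs, as far as we know, there has been neither a classification of the simple modules of the divided power form nor an analogue of Lusztig's formula. One obstacle is that an $\imath$quantum group has no evident triangular decomposition.

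De Commer, Neshveyev, Tuset and Yamashita related $\imath$quantum groups to the cyclotomic Knizhnik--Zamolodchikov (KZ) equations \cite{Enr07,DNTY19}, and proved an equivalence for a formal parameter \cite{DNTY23}. This is the analogue of Drinfeld's theorem \cite{Dr90}. It cannot be specialized to a root of unity, where the KZ associators have poles and the categories need not be semisimple.

Here we prove the equivalence at roots of unity of odd order $\ell>h+12$, for every involution of every simple Lie algebra, and we deduce Lusztig's formula for $\imath$quantum groups.

\subsection{The main theorem and consequences}
Let $G$ be a simply connected simple complex group with Lie algebra $\g$. Let $\theta$ be an involution of $G$, let $K=G^\theta$, and let $\g=\kk\oplus\p$ be the eigenspace decomposition. The invariant form $(\cdot\mid\cdot)$ gives the short roots of $\g$ square length $2$. Let $h$ be the largest Coxeter number among $\g$ and the simple ideals of $\kk$. We fix coprime positive integers $\ell,v$ with
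\begin{equation}\label{eq:ell}
\ell\text{ odd},\qquad \ell>h+12,\qquad 3\nmid\ell\text{ in type }G_2,\qquad 8\mid v,
\end{equation}
and put $\zeta=e^{\pi iv/\ell}$ and $\kappa_0=-\ell/v$. Every primitive $\ell$-th root of unity has this form.

Let $\Rep_\zeta(K)$ be the category of finite-dimensional modules over Lusztig's quantum group of $K$. Let $\cO^\theta$ be the Kazhdan--Lusztig category of the $\theta$-twisted affine Lie algebra at shifted level $\kappa_0$. Let $\Rep^\imath_\zeta$ be the category of finite-dimensional integrable modules over the $\imath$quantum group with divided powers and standard parameters, in the sense of Definition~\ref{df:rep}.

\begin{thmalph}[Theorem~\ref{thm:main}]
There are equivalences of abelian categories
\[
\Rep_\zeta(K)\xrightarrow{\ \simeq\ }\cO^\theta\xrightarrow[F]{\ \simeq\ }\Rep^\imath_\zeta
\]
whose composite preserves dimensions. On tilting modules, $F$ turns fusion with an untwisted tilting module into the tensor product with the corresponding tilting module of $U_\zeta(\g)$.
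\end{thmalph}

The first arrow combines known theorems \cite{KL,Fie06}, and the new content is $F$. By Corollary~\ref{coro:lusztig}, the simple objects of $\Rep^\imath_\zeta$ are indexed by the dominant weights of $K$, and their classes are given by Kazhdan--Lusztig polynomials of the affine Weyl group of $K$. The corollary also gives the composition factors of the restriction of any finite-dimensional $U_\zeta(\g)$-module.

\subsection{Main ideas of the proof}
We follow the strategy of Liu and Wang \cite{LW26a}. They compute the braiding of a generating object on bottom degrees, and then let a recognition theorem based on \cite{KW93} replace a comparison of associators. That theorem concerns semisimple categories, so a different one is needed here.

We deform the level over $R=\C[[t]]$. Over the fraction field both sides are semisimple, and by \cite{DNTY23} they become equivalent after a field extension. They thus define two integral forms of one module category, and we have to show that these forms coincide.

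Section~\ref{sec:fusion} constructs the affine form and shows that it contains the braiding around the twisted point. Section~\ref{sec:recognition} proves that a form containing this braiding is unique, subject to a nonvanishing condition on products (Theorem~\ref{thm:recognition}). The main step uses the eigenvalues of the braiding to identify its action on Frobenius pullbacks. Section~\ref{sec:main} passes from tilting modules to all modules.

Several other ingredients have earlier sources. Deformation of the level, and the morphisms $\sigma_j$ of Subsection~\ref{subsec:untwisted}, come from \cite{KL}. That subsection is a deformed version of their theorem, which we prove in the form we need. Deducing rigidity from a unit summand is also in \cite{KL,EP24}. The use of the $K$-matrix to generate most of a quantum symmetric space appears in \cite{DM20}, and the use of the Steinberg module as a splitting object in \cite{BEO23}.

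\section{Preliminaries}

Let $\hbar$ be a complex variable. Put $q^x=e^{\pi i\hbar x}$, $\kappa=-1/\hbar$, $t=\hbar-v/\ell$, $R=\C[[t]]$ and $\F=\C((t))$. Write $\zeta^x$ for the value of $q^x$ at $t=0$. A bar denotes reduction modulo the maximal ideal. An element of a free module over a local ring is \textbf{primitive} if its reduction is nonzero.

\subsection{Quantum groups at roots of unity}
The group $K$ is connected. Let $T_K$ be a maximal torus, $P_K\supset P_K^+$ its weights and dominant weights, $\rho_K$ the half-sum of positive roots, and $E(\mu)$ the irreducible $K$-modules. The centralizer of $T_K$ is a maximal torus of $G$. The restrictions of its roots span a lattice $Q'\subset P_K$, and
\begin{equation}\label{eq:half}
2\rho_K\in Q',\qquad (Q'\mid P_K)\subset\tfrac12\Z.
\end{equation}
By \eqref{eq:ell}, $\zeta^{(\al\mid\al)/2}$ has order $\ell$ for every root $\al$ of $\g$ or $\kk$. We define $\Rep_\zeta(G)$ and $\Rep_\zeta(K)$ with these parameters.

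Let $U=U_q(\g)$ over $\F$, with coproduct $E_i\mapsto E_i\ot1+K_i\ot E_i$ and $F_i\mapsto F_i\ot K_i^{-1}+1\ot F_i$. We use the braiding $c$ of \cite{BK19}. A \textbf{$U$-lattice} is an $R$-lattice in a finite-dimensional module of type $1$ that is stable under the divided powers and the weight projections. Let $\Delta(\la)\subset\nabla(\la)$ be the Weyl and dual Weyl lattices in the simple module $V(\la)$. They are the smallest and largest $U$-lattices with a given highest weight space.

Call a dominant weight $\la$ \textbf{small} if $\langle\la+\rho,\al^\vee\rangle<\ell$ for all $\al>0$. The coefficients of a coroot are at most $6$, so every dominant weight below a sum of two fundamental weights is small.

Put $V_i=\Delta(\om_i)$. For a word $\bi$ in the nodes, let $V_\bi$ be the tensor product of the $V_i$, and let $v^+$ be the product of the highest weight vectors. We write $\ul\la$ for a word whose fundamental weights add up to $\la$. Its ordering will not matter, since braidings rescale $v^+$ by units.

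\begin{lm}[\cite{And92,AP95,Lus93}]\label{lm:standard}\leavevmode
\begin{enumerate}
\item If $\la$ is small, then $\Delta(\la)=\nabla(\la)$ and its quantum dimension is a unit. A $U$-lattice in a sum of such $V(\la)$ is a direct sum of Weyl lattices.
\item The $V_\bi$ are tilting, and homomorphisms between them commute with base change. Every indecomposable tilting module is a summand of some $V_\bi$. There is a surjection $V_{\ul\la}\to\nabla(\la)$, and every map $V_\bi\to\nabla(\la)$ lifts along it.
\item The category $\Rep_\zeta(G)$ has enough projectives, and they coincide with the injectives. They are tilting, and include the Steinberg module $\St$ of highest weight $(\ell-1)\rho$. Their characters span the ideal generated by $\ch\St$ in the character ring. The same holds for $K$.
\end{enumerate}
\end{lm}

\subsection{Quantum symmetric pairs}
Take $\theta$ in the standard form attached to its Satake diagram $(I_\bullet,\tau)$. It acts on weights by $\Theta=-w_\bullet\tau$. Let $\gamma$ be the diagram automorphism in its inner class. Put $B_i=F_i$ for $i\in I_\bullet$, and
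\[
B_i=F_i-c_iz_{\tau i}T_{w_\bullet}(E_{\tau i})K_i^{-1}\qquad(i\notin I_\bullet).
\]
Here the $z_i$, with $z_{\tau i}=\pm z_i$, are the constants in the definition of $\theta$ \cite{Kol14}, and $c_i=c_{\tau i}$ are rational powers of $q$. All choices of the $c_i$ are conjugate under the torus.

The \textbf{$\imath$quantum group} $B\subset U$ is generated by the $B_i$, the $E_i$ with $i\in I_\bullet$, and the $K_\la$ with $\Theta\la=\la$. It is a right coideal, so $f\ot\Id_V$ is $B$-linear whenever $f$ is.

The \textbf{universal $K$-matrix} \cite{BK19} is a natural invertible operator $\cK$ on $U$-modules with the following properties.
\begin{enumerate}
\item[(K1)] The map $\cK_V:V\to\gamma^*V$ is $B$-linear.
\item[(K2)] $\cK_{V\ot W}=(\cK_V\ot\Id)\,c_{\gamma^*W,V}\,(\cK_W\ot\Id)\,c_{V,W}$.
\item[(K3)] $\cK=\mathfrak X\,\xi\,T_{w_\bullet}^{-1}T_{w_0}^{-1}$, where $\mathfrak X-1$ raises weights and $\xi$ acts on weight spaces by units of $R$.
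\end{enumerate}
Thus $\cK_V$ sends the weight $\nu$ of $V$ to weights $\geq\Theta\nu$ of $\gamma^*V$. Its component of weight $\Theta\nu$ is invertible on each $U$-lattice.

\begin{lm}\label{lm:cyclic}
The vectors $B_{i_1}\cdots B_{i_r}v^+$ span $V(\la)$, and they span $\Delta(\la)$ over $R$ if $\la$ is small. The operator $\cK$ preserves all $U$-lattices. It induces a natural operator on $\Rep_\zeta(G)$ satisfying \textup{(K2)}.
\end{lm}
\begin{proof}
The first statement holds with $F_i$ in place of $B_i$, because $F_i^{(n)}$ kills a small module for $n\geq\ell$. Since $B_i-F_i$ raises weights, it follows for the $B_i$ by induction on the weight.

On $V_i$, the vector $\cK^{-1}v^+$ is integral by (K3), and $\cK^{-1}\gamma(b)v^+=b\cK^{-1}v^+$ for $b\in B$. So $\cK^{-1}$ is integral, and its determinant is a unit by (K3). By (K2), $\cK$ preserves each $V_\bi$, and hence the projective lattices. Every $U$-lattice and every object of $\Rep_\zeta(G)$ has a projective presentation, which gives the rest.
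\end{proof}

\begin{df}\label{df:rep}
Let $O_R(G)$ be the $R$-span of the matrix coefficients of all $U$-lattices. Let $O_R^\imath$ be its image under restriction to $B$. We define $\Rep^\imath_\zeta$ as the category of finite-dimensional comodules over the coalgebra $O_R^\imath/tO_R^\imath$.
\end{df}

The algebra dual to $O^\imath_R$ consists of the elements of the completion of $B$ that preserve all $U$-lattices. It is therefore the completed divided power form of $B$; compare \cite{BW18,BSo22}.

\subsection{The formal comparison theorem}\label{subsec:formal}
Let $\Om=\Om^\kk+\Om^\p$ be the Casimir tensor, and let $C$ and $C^\kk$ be the Casimir elements of $\g$ and $\kk$. For a $K$-module $E$ and $G$-modules $V,W$, consider on $E\ot V\ot W$ the equation
\begin{equation}\label{eq:KZ}
H'(w)=\hbar\left(\frac{2\Om^\kk_{01}+C^\kk_1}{w}+\frac{\Om_{12}}{w-1}+\frac{\Om^\kk_{12}-\Om^\p_{12}}{w+1}\right)H(w).
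\end{equation}
Let $H_0$ and $H_1$ be the fundamental solutions normalized at $0$ and $1$. They are meromorphic in $\hbar\in\C$, and so is $\Psi=H_1^{-1}H_0$.

Let $\cD$ be the Drinfeld category of $G$-modules, with the KZ associator and the braiding $\mathrm{flip}\circ q^{-\Om}$. The associator $\Psi$ makes the $K$-modules a right module category $\cD^\theta$ over $\cD$ \cite{Enr07}. It carries the twisted braiding
\begin{equation}\label{eq:e}
e_{E,V}=q^{-2\Om^\kk_{01}-C^\kk_1}:E\ot V\to E\ot\theta^*V.
\end{equation}

\begin{thm}[{\cite{Dr90}, \cite[Theorem~3]{DNTY23}}]\label{thm:formal}
Over $\C[[\hbar]]$, the category $\cD$ is braided equivalent to the category of $U_q(\g)$-modules. There is a compatible module equivalence from $\cD^\theta$ to the category of direct summands of their restrictions to $B$. Both reduce to the identity modulo $\hbar$. The operator $e_{\C,V}$, followed by a monoidal isomorphism between $\theta^*$ and $\gamma^*$, corresponds to $\cK_V$.
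\end{thm}
\begin{proof}
This is the cited result when $\kk$ is semisimple. Otherwise $\gamma=1$, and the centre of $\kk$ is spanned by an element $Z$ with imaginary eigenvalues. The cited result then has an extra term $aZ_1/w$ in \eqref{eq:KZ} and an extra factor $e^{-\pi iaZ_1}$ in \eqref{eq:e}, for some $a\in\mathbb R[[\pi i\hbar]]$. We show that $a=0$.

Let $\phi_1$ be the automorphism of $U$ that negates $E_i,F_i$ for $i\notin I_\bullet$. Let $\phi_2$ be $\tau$ followed by a torus automorphism that corrects the signs $z_i/z_{\tau i}$. Both preserve $B$. The abelianization of $\kk$ is spanned by the classical limits of the $B_i$ with $i\notin I_\bullet$ and by the elements $\al_i^\vee-\al_{\tau i}^\vee$. These are negated by $\phi_1$ and $\phi_2$, respectively. So some $\phi\in\{\phi_1,\phi_2\}$ negates $Z$.

By (K1) and (K3), $\phi(\cK)\cK^{-1}$ commutes with $B$ and preserves highest weight lines. By Lemma~\ref{lm:cyclic} it is scalar on each $V(\la)$, and by (K2) it lies in the centre $Z(G)$. Hence $\phi$ fixes $\cK^m$ for $m=2|Z(G)|$. On the isotypic component of type $E(\mu)$, the operator $\cK^m$ acts by $q^{-m(\mu\mid\mu+2\rho_K)}e^{-m\pi ia\mu(Z)}$. So $e^{2m\pi ia\mu(Z)}=1$ for all $\mu$, and $a=0$.
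\end{proof}

Let $E^\imath(\mu)$ be the simple $B$-module corresponding to $E(\mu)$.

All the categories in Theorem~\ref{thm:formal} are defined over the field of meromorphic functions of $\hbar$. This field embeds in both $\C((\hbar))$ and $\F$. Fix an algebraically closed field $\KK$ that contains these two fields compatibly with the embeddings. Extend the valuation of $\F$ to a $\mathbb Q$-valued valuation of $\KK$, with ring $\cR$, maximal ideal $\m$ and residue field $\Bbbk$. We will use the equivalences of Theorem~\ref{thm:formal} over $\KK$.

\subsection{Twisted affine Lie algebras at negative levels}
The Lie algebra $\hat\g^\theta$ has modes $a(n)$, with $a\in\kk$ and $n\in\Z$, or $a\in\p$ and $n\in\frac12+\Z$. At shifted level $\kappa$,
\[
[a(m),b(n)]=[a,b](m+n)+m\delta_{m+n,0}\bigl(\kappa(a\mid b)-\tfrac12\Tr(\operatorname{ad}a\operatorname{ad}b)\bigr).
\]
All modules are smooth and $K$-integrable. Let $\hat\Delta^\theta(\mu)$ be the Weyl module over $R$ with bottom degree $E(\mu)$, and let $\hat\nabla^\theta(\mu)$ be the dual Weyl module. The Sugawara operator $L(0)$ acts on the bottom degree by $C^\kk/2\kappa$ plus a constant.

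Let $\cO^\theta$ be the category of finite-length modules at $\kappa_0$ whose composition factors are simple quotients of Weyl modules. These definitions and the next lemma also apply to $\theta=\Id$ and $K=G$, in which case we drop the superscript.

\begin{lm}\label{lm:roots}
For $\mu\in P_K$, the integral real roots of $\hat\g^\theta$ at $\kappa_0$ are those of the affine Lie algebra of $\kk$ at the same shifted level, with the same pairings. The category $\cO^\theta$ is a highest weight category for the dominance order on $P_K^+$. The reduction of $\hat\Delta^\theta(\mu)$ is simple if the numbers $n_\al=\langle\mu+\rho_K,\al^\vee\rangle$, for $\al>0$, are all less than $\ell$ or all divisible by $\ell$.
\end{lm}
\begin{proof}
After adjoining a derivation, $\hat\g^\theta$ is an affine Kac--Moody algebra \cite[Chapter~8]{Kac90}, whose Weyl vector restricts to $\rho_K$ \cite{KMP08}. So a real root $\al+n\delta$ is integral exactly when
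\[
2(\mu+\rho_K\mid\al)+2n\kappa_0\in(\al\mid\al)\Z.
\]
If $n\notin\Z$, then $2n\kappa_0\notin\frac12\Z$, and this condition fails by \eqref{eq:half}. If $n\in\Z$, then $\al$ is a root of $\kk$. This proves the first statement.

The Jantzen sum formula for generalized Verma modules \cite{Jan77,GK07} now gives the sum of the proper terms of the Jantzen filtration as
\[
\sum_{\al>0}\ \sum_{0<m\ell<n_\al}\bigl[\hat\Delta^\theta(\mu-(n_\al-m\ell)\al)\bigr].
\]
Here the classes are extended antisymmetrically for the dot action of the Weyl group of $K$. Only dominant weights below $\mu$ occur, so the usual highest weight structure of parabolic category $\cO$ is compatible with the dominance order. In the first case the sum is empty. In the second, the terms $m$ and $n_\al/\ell-m$ cancel.
\end{proof}

\section{Fusion of twisted modules at negative rational levels}\label{sec:fusion}

This section constructs the affine integral form. Its structure maps are computed on bottom degrees over $\F$, and then shown to preserve lattices. Everything here includes the case $\theta=\Id$.

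\subsection{Bottom degrees of tensor products}
Since $\kappa$ is not constant, comparison of $L(0)$-eigenvalues shows that the Weyl modules over $\F$ are simple and have no nonsplit extensions. Let $\cO^\theta_\F$ be the category of their finite direct sums. For such a module $N$, let $N[d]$ be the sum of the $L(0)$-eigenspaces with eigenvalue congruent to $d\in\C$ modulo $t$. Let $\pi_d$ be the projection onto it.

A \textbf{lattice} in $N$ is a submodule $M=\bigoplus_dM[d]$ over $R$ such that each $M[d]$ is an $R$-lattice in $N[d]$. Its reduction has the character of a finite sum of Weyl modules, and so lies in $\cO^\theta$. By Nakayama's lemma in each degree, $M$ is finitely generated.

Let $M,N$ be twisted modules and $X$ an untwisted module. An \textbf{intertwining map} is a linear map $I:M\ot X\to\prod_dN[d]$ such that
\begin{equation}\label{eq:ward}
a[f]_\infty I(m\ot x)=I(a[f]_0m\ot x)+I(m\ot a[f]_1x).
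\end{equation}
Here $f$ lies in $\C[u^{\pm1},(u-1)^{-1}]$ if $a\in\kk$, and in $u^{1/2}$ times this ring if $a\in\p$. The operator $a[f]_z$ is obtained by expanding $f$ at $z$ and replacing $u^n$, or $(u-1)^n$ for $z=1$, by $a(n)$. The next lemma is the twisted form of \cite[Lemma~3.3]{LW26a}.

\begin{lm}\label{lm:bottom}
Let $M,X$ be Weyl modules and $N$ a dual Weyl module, over $\C$, $R$ or $\F$. Each matrix coefficient of an intertwining map is a linear combination, over the base ring, of those between the bottom degrees. In particular, the map is determined by an element of $\Hom_K(M(0)\ot X(0),N(0))$.
\end{lm}
\begin{proof}
The contragredient of $N$ is a Weyl module, so we can use induction on the sum of the three degrees. To remove a mode $a(-n)$ from $m$, apply \eqref{eq:ward} with $f=u^{-n}$. To remove it from the contragredient vector, take $f=u^n$. To remove it from $x$, take $f=(u-1)^{-n}$ or $f=u^{1/2}(u-1)^{-n}$. In each case all the other terms have smaller total degree.
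\end{proof}

Over $\F$ every such $K$-map comes from an intertwining map, and fusion is described by the KZ equations \cite{TK88,dBHO01,HK23}. We recall how. Let $M\bt X$ be the module with bottom degree $M(0)\ot X(0)$, and let $I$ correspond to the identity. Put
\[
\cY(x,z)m=z^{L(0)}I(z^{-L(0)}m\ot z^{-L(0)}x).
\]
Consider the product and the iterate
\begin{equation}\label{eq:series}
\cY(x_2,z_2)\cY(x_1,z_1)m,\qquad \cY\bigl(\cY(x_2,z_2-z_1)x_1,z_1\bigr)m.
\end{equation}
By the Sugawara formula for $L(-1)$ and \eqref{eq:ward}, their bottom-degree components $\varphi$ satisfy
\[
\kappa z_1\partial_{z_1}\varphi=\varphi\circ\left(\Om^\kk_{01}+\frac{C^\kk_1-C_1}{2}+\frac{z_1\Om^\kk_{12}+\sqrt{z_1z_2}\,\Om^\p_{12}}{z_1-z_2}\right).
\]
For $z_1=w^2$ and $z_2=1$, the solutions are constant maps composed with $w^{\hbar C_1}H(w)^{-1}$, where $H$ solves \eqref{eq:KZ}. As in Lemma~\ref{lm:bottom}, all other matrix coefficients are combinations of these over $\F[z_1^{\pm1/2},z_2^{\pm1/2},(z_2-z_1)^{-1}]$.

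Hence the two series in \eqref{eq:series} converge coefficientwise in $t$ in their respective regions. They continue analytically to $0<z_1<z_2$, and the associator is the isomorphism that identifies them. On bottom degrees it is $\Psi$, up to the coboundary of $2^{\hbar C/2}$ that arises from $1-w^2\sim2(1-w)$. So $(\cO_\F,\cO^\theta_\F)$ is equivalent to $(\cD,\cD^\theta)$ over $\F$.

The braiding $X_1\bt X_2\to X_2\bt X_1$ and the twisted braiding $M\bt X\to M\bt\theta^*X$ are defined by
\begin{equation}\label{eq:braidings}
\cY(x_2,1)x_1\mapsto e^{L(-1)}\cY(x_1,e^{\pi i})x_2,\qquad \cY(x,1)m\mapsto\cY(x,e^{2\pi i})m.
\end{equation}
We insert the values of $L(0)$, as in \cite[Theorem~3.6]{LW26a}. On bottom degrees these maps are then $\mathrm{flip}\circ q^{-\Om}$ and $q^{C_1}e_{M(0),X(0)}$.

\subsection{Tensor products of lattices}
For lattices $M$ and $X$, let $M\bt X$ be the $R$-span of the vectors $\pi_d\cY(x,1)m$ with $m\in M$ and $x\in X$.

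\begin{prop}\label{prop:lattices}
The module $M\bt X$ is a lattice. The unit isomorphisms, the associators and the maps \eqref{eq:braidings} restrict to isomorphisms of lattices.
\end{prop}
\begin{proof}
By \eqref{eq:ward} with $f=u^n$, the span is a submodule, and it spans the whole module over $\F$. A power of $t$ multiplies $M$ and $X$ into sums of Weyl lattices. By Lemma~\ref{lm:bottom}, a power of $t$ then multiplies $M\bt X$ into a sum of dual Weyl lattices. So it is a lattice.

The operators $z^{\pm L(0)}$ and the components of $e^{\pm L(-1)}$ preserve every lattice. This proves the claim for \eqref{eq:braidings}. The identity $M\bt\hat\Delta(0)=M$ follows by using \eqref{eq:ward} to reduce $x$ to the vacuum vector.

For the associator, identify the two triple products over $\F$ with one module $N$. Fix a linear form $n'$ on some $N[d']$. For homogeneous lattice vectors $m,x_1,x_2$, pairing \eqref{eq:series} with $n'$ gives a single function $\psi(z_1,z_2)$. In the region of the product,
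\[
\psi=\sum_d\bigl\langle n',\cY(x_2,z_2)\pi_d\cY(x_1,z_1)m\bigr\rangle.
\]
Each coefficient of a power of $t$ in the $d$-th term is $z_1^{d-d_0}$ times a polynomial in $\log z_1$, where $d_0$ does not depend on $d$. Expansions at a regular singular point are unique. So $\psi$ has no pole in $t$ exactly when no term has one.

The operators $z_i^{L(0)}$ preserve lattices, so we may test all these terms at $z_1=z_2=1$. It follows that $n'$ is integral on $(M\bt X_1)\bt X_2$ exactly when none of the functions $\psi$ has a pole in $t$. The expansion in $z_2-z_1$ gives the same criterion for $M\bt(X_1\bt X_2)$. The two lattices thus have the same dual in each degree, and they are equal.
\end{proof}

\subsection{Tilting lattices}
Put $\vac=\hat\Delta(0)$, $\hat V_i=\hat\Delta(\om_i)$ and $\hat M=\hat\Delta^\theta(0)$. Their reductions are simple by Lemma~\ref{lm:roots}. Let $\hat V_\bi$ be the iterated product of the $\hat V_i$, and put $\hat M_\bi=\hat M\bt\hat V_\bi$.

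For lattices $M,N$, the module $\Ext^1(M,N)$ is torsion, and there is an exact sequence
\[
0\to\Hom(M,N)/t\to\Hom(\bar M,\bar N)\to\Ext^1(M,N)[t]\to0.
\]
Hence
\begin{equation}\label{eq:ext}
\Ext^1(M,N)=0\iff\dim\Hom(\bar M,\bar N)\leq\dim\Hom(M_\F,N_\F).
\end{equation}
This holds when $\bar M$ has a Weyl filtration and $\bar N$ has a dual Weyl filtration.

Conversely, any object of a highest weight category has a filtration by quotients of Weyl modules. The number with a given highest weight is the dimension of the space of maps to the corresponding dual Weyl module. Comparing characters, we see that $\bar M$ has a Weyl filtration if \eqref{eq:ext} holds for all $N=\hat\nabla^\theta(\nu)$. The dual statement holds as well.

\begin{prop}\label{prop:tilting}\leavevmode
\begin{enumerate}
\item An untwisted lattice whose constituents over $\F$ have small highest weights is a direct sum of Weyl lattices.
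\item Each $\hat V_i$ is rigid. For a summand $S$ of $\hat V_\bi$, the functor $-\bt S$ is exact.
\item The reductions of the $\hat M_\bi$ are tilting, and homomorphisms between the $\hat M_\bi$ commute with reduction. Every indecomposable tilting module in $\cO^\theta$ is a summand of one of these reductions.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For small $\la$, Lemma~\ref{lm:roots} shows that every lattice in $\hat\Delta(\la)_\F$ is isomorphic to $\hat\Delta(\la)=\hat\nabla(\la)$. By \eqref{eq:ext}, these lattices have no extensions.

(2) Let $\om_{i^*}=-w_0\om_i$. By (1), $\vac$ is a direct summand of $\hat V_i\bt\hat V_{i^*}$. Take the inclusion as coevaluation, and the projection composed with the braiding as evaluation. The zigzag composites can be computed in the ribbon category $\cD$. They equal $(\dim_qV_i)^{-1}$ up to a sign and a power of $q$, so they are units. Hence $\hat V_i$ is rigid.

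The functor $-\bt S$ therefore has both adjoints. So it preserves kernel--cokernel pairs of lattices, and these are the short exact sequences.

(3) Suppose that $\bar M$ has a Weyl filtration. A map from $\overline{M\bt\hat V_i}$ to a dual Weyl module is determined by the associated intertwining map. Applying Lemma~\ref{lm:bottom} along the filtration gives the inequality in \eqref{eq:ext}. So $\overline{M\bt\hat V_i}$ has a Weyl filtration. If $\bar M$ has a dual Weyl filtration, then so does $\overline{M\bt\hat V_i}$, because
\[
\Ext^1(\hat\Delta^\theta(\nu),M\bt\hat V_i)=\Ext^1(\hat\Delta^\theta(\nu)\bt\hat V_{i^*},M)=0.
\]
The first two claims follow by induction and \eqref{eq:ext}.

Given $\mu\in P_K^+$, choose a $\theta$-stable Borel subgroup of $G$ that contains the Borel subgroup of $K$ and makes $\mu$ dominant. The orbit sums of its simple coroots form a basis of the cocharacters of $T_K$. So $\mu$ is the restriction of a dominant weight $\la$. Then $\mu$ is maximal among the Weyl factors of the reduction of $\hat M_{\ul\la}$, which gives the last claim.
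\end{proof}

\begin{lm}\label{lm:primitive}
The following statements hold over $R$, and also after tensoring the morphism spaces with $\cR$.
\begin{enumerate}
\item Let $S\neq0$ be a summand of some $\hat V_\bj$. If $f:\vac\to\hat V_\bi$ or $f:\hat V_\bi\to\vac$ is primitive, then so is $\Id_S\bt f$. In the second case $\Id_{\hat M}\bt f$ is also primitive.
\item If $f:\hat M_\bi\to\hat M$ and $f':\hat M_\bj\to\hat M$ are primitive, then so is $f'\circ(f\bt\Id)$.
\end{enumerate}
\end{lm}
\begin{proof}
The reductions of $\vac$ and $\hat M$ are simple. So a primitive map into one of them is surjective, and a primitive map out of $\vac$ is injective with torsion-free cokernel. The product $\bt$ preserves surjections by definition, and $S\bt-$ is exact. This proves both statements over $R$.

They say that certain complex linear maps are injective and that a complex bilinear map has no zero divisors. By the Nullstellensatz, these properties persist over $\Bbbk$.
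\end{proof}

\section{Recognition of integral forms}\label{sec:recognition}

We now characterize the integral forms on the quantum side by a few of their morphisms. Let
\[
\cQ(\bi,\bj)\subset\Hom_U(V_\bi,V_\bj)_\KK,\qquad\cQ^\imath(\bi,\bj)\subset\Hom_B(V_\bi,V_\bj)_\KK
\]
consist of the maps that send $\cR\ot V_\bi$ into $\cR\ot V_\bj$.

Choose isomorphisms over $\KK$ between each $V_i$ and the image of $\hat V_i$ under Theorem~\ref{thm:formal}. They identify $\cR\ot\Hom(\hat V_\bi,\hat V_\bj)$ and $\cR\ot\Hom(\hat M_\bi,\hat M_\bj)$ with lattices $\cA(\bi,\bj)$ and $\cA^\imath(\bi,\bj)$ in the same two spaces. By Proposition~\ref{prop:lattices}, $\cA$ contains $c^{\pm1}$ and is closed under composition and tensor products. The family $\cA^\imath$ contains $\cA$, and is closed under composition and under $f\mapsto f\ot\Id$.

\subsection{The untwisted form}\label{subsec:untwisted}
Let $\sigma_j:V_{\ul{2\om_j-\al_j}}\to V_j\ot V_j$ be an isomorphism between the summands $\Delta(2\om_j-\al_j)$, extended by zero. Transposition for the contravariant forms preserves $\cQ$, tensor products and the set of braidings. The transpose $\sigma_j^t$ is a unit multiple of the inverse isomorphism between these summands. Let $\cW\subset\cQ$ be generated over $\cR$ by the identities, $c^{\pm1}$, $\sigma_j$ and $\sigma_j^t$, under composition and tensor products.

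A vector $x\in\cR\ot V_\bi$ of weight $\nu$ is a \textbf{leading term at $\mu$} if some $g:V_{\ul{\mu+\nu}}\to V_{\ul\mu}\ot V_\bi$ in $\cW$ satisfies
\[
g(v^+)=v^+\ot x+(\text{terms whose first factor has lower weight}).
\]

\begin{lm}\label{lm:leading}
Every weight vector is a leading term at all sufficiently dominant $\mu$.
\end{lm}
\begin{proof}
Leading terms at $\mu$ of a fixed weight form an $\cR$-module, and they are preserved by $\cW$. Tensoring with identities on the left shows that they remain leading terms when a dominant weight is added to $\mu$.

Suppose that $\ul\la$ contains $j$, and put all the letters $j$ first. The map $\sigma_j\ot\Id$ shows that $F_jv^+\ot v^+\ot\cdots\ot v^+\in V_{\ul\la}$ is a leading term at $\om_j$. Under the braidings of the factors $V_j$, this vector generates the weight space $\la-\al_j$. Hence $F_jv^+\in V_{\ul\la}$ is the leading term at $\om_j$ of some $g'$.

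Now let $x$ be the leading term of $g$ at $\mu$, and put $\la=\mu+\nu$. Then $g(F_jv^+)=v^+\ot F_jx+\cdots$. If $\ul\la$ does not contain $j$, then $F_jx=0$. Otherwise $F_jx$ is the leading term of $(\Id\ot g)g'$ at $\mu+\om_j$. The $F_j$ generate $V_i$ from $v^+$, so the lemma holds for words of length one.

Finally, let $x$ be the leading term of $g$ at $\mu$, and let $y$ be that of $g''$ at $\mu+\nu$. The leading term of $(g\ot\Id)g''$ is $x\ot y$ plus terms whose second factor has higher weight. We conclude by induction on the length of the word and downward induction on the weight of $y$.
\end{proof}

\begin{prop}\label{prop:untwisted}
The isomorphisms defining $\cA$ can be chosen so that $\cA=\cQ$.
\end{prop}
\begin{proof}
Rescaling the isomorphisms changes the valuations of the $\sigma_j$ through the Cartan matrix, which is invertible over $\mathbb Q$. So we can make every $\sigma_j$ primitive in $\cA$. By Proposition~\ref{prop:tilting}(1), it is then an isomorphism between two summands. Hence $\sigma_j^t\in\cA$, and $\cW\subset\cA$.

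Let $f\in\cQ(\emptyset,\bi)$. By Lemma~\ref{lm:leading}, $f(1)$ is the leading term of some $g\in\cW$ at $\mu=(n\ell-1)\rho$, for large $n$. Let $\epsilon$ be the projection of $V_{\ul\mu}$ onto $V(\mu)$ over $\KK$. A $U$-map $V(\mu)\to V(\mu)\ot V_\bi$ is determined by its leading term. Therefore
\[
(\epsilon\ot\Id)\,g\,\epsilon=\epsilon\ot f.
\]
The affine Weyl module of weight $\mu$ is simple by Lemma~\ref{lm:roots}. So it is a summand of the tilting reduction of $\hat V_{\ul\mu}$, and lifting the idempotent gives $\epsilon\in\cA$. Thus $\epsilon\ot f\in\cA$, and $f\in\cA$ by Lemma~\ref{lm:primitive}(1).

The transposed identity gives $\cQ(\bi,\emptyset)\subset\cA$ in the same way. In particular $\cA$ contains the evaluations and coevaluations of $\cQ$. Hence $\cQ\subset\cA$.

If the inclusion is strict, then by duality some primitive $f\in\cQ(\emptyset,\bi)$ lies in $\m\cA$. The reduction of $\Id_\St\ot f$ is injective, so it splits by Lemma~\ref{lm:standard}(3). Lifting a splitting to $\cQ$ shows that the idempotent defining $\St$ lies in $\m\cA$. This is impossible for a nonzero idempotent.
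\end{proof}

We keep this choice from now on. The proof applies equally to $[\kk,\kk]$ with the restricted form.

\subsection{The quantum symmetric space and the braiding eigenvalues}
Call $\la$ \textbf{spherical} if the irreducible $G$-module of highest weight $\la$ has a nonzero $K$-invariant linear form. Such a form is unique up to a scalar, and $\Theta\la=-\la$. The monoid of spherical weights has generators $\la_1,\dots,\la_r$, each of the form $\om_i$, $2\om_i$ or $\om_i+\om_{\tau i}$ \cite{DP83}. By Theorem~\ref{thm:formal}, the same description holds for $B$-invariant forms on $V(\la)$.

Let $A\subset O_R(G)$ be the subalgebra of functions that are left invariant under $B$. The algebra $U$ acts on it by right translation. Taking matrix coefficients identifies $\Hom_B(V_\bi,R)$ with $\Hom_U(V_\bi,A)$.

Call $p\in\Hom_B(V_{\ul\la},R)$ \textbf{monic} if $p(v^+)$ is a unit. Tensor products of monic forms are monic. The filtration in part (3) below is known in other settings \cite{BSo24}.

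\begin{lm}\label{lm:monic}\leavevmode
\begin{enumerate}
\item There is a monic form $p_\la$ for every spherical $\la$.
\item For $\la=\om_i-\Theta\om_i$, a monic form can be obtained by composing $\cK_{V_i}\ot\Id$ with maps of $U$-lattices.
\item The module $A$ has a filtration with one factor $\nabla(\la)$ for each spherical $\la$. For any choice of the $p_\la$, every $f\in\Hom_B(V_\bi,R)$ is a sum $\sum p_\la g_\la$, where the $g_\la:V_\bi\to V_{\ul\la}$ are maps of $U$-lattices.
\end{enumerate}
\end{lm}
\begin{proof}
(1) It suffices to treat the generators $\la_j$, which are small. By Lemma~\ref{lm:cyclic}, the invariant form on $V(\la_j)$ can be normalized by $p(v^+)=1$. It is then integral on the summand $\Delta(\la_j)$ of $V_{\ul{\la_j}}$.

(2) Let $V_{i'}$ be dual to $\gamma^*V_i$, and let $f=\mathrm{ev}\circ(\cK_{V_i}\ot\Id)$ on $V_i\ot V_{i'}$. The map $1-\Theta$ preserves the positive root cone. So by (K3), $f$ is supported on weights $\leq\la$ and takes a unit value in weight $\la$.

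Decompose $V_i\ot V_{i'}$ into small Weyl lattices. By Lemma~\ref{lm:cyclic}, $f$ vanishes on those whose highest weight is not $\leq\la$. Hence $f$ takes a unit value on the highest weight vector of a summand $\Delta(\la)$. Compose $f$ with $V_{\ul\la}\to\Delta(\la)\to V_i\ot V_{i'}$.

(3) Order the spherical weights by height, and intersect $A$ with the partial sums of $A_\F=\bigoplus V(\la)$. The form $p_\la$ gives a highest weight vector $a_\la\in A$ with $a_\la(1)=1$. Evaluation at $1$ shows that the factor indexed by $\la$ has highest weight space $Ra_\la$. So this factor lies in $\nabla(\la)$. It also contains the image of $V_{\ul\la}$, which is $\nabla(\la)$. The last claim follows by descending along the filtration, using the lifting property in Lemma~\ref{lm:standard}(2).
\end{proof}

For a module $V$ over the adjoint group $G_{\mathrm{ad}}$, let $V^{[1]}\in\Rep_\zeta(G)$ be its pullback under Lusztig's Frobenius map \cite{Lus93}. The braiding between such modules is the flip. By (K2), $\cK$ therefore acts on them through an element $g\in G_{\mathrm{ad}}$. Put $s=\gamma g$, an element of $\widetilde G=G_{\mathrm{ad}}\langle\gamma\rangle\subset\operatorname{Aut}\g$.

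\begin{lm}\label{lm:frobenius}
The conjugacy class of $\theta$ is the unique closed $G$-orbit in the closure of the class of $s$.
\end{lm}
\begin{proof}
Let $\la$ be a $\gamma$-fixed dominant weight in the root lattice, and let $\gamma$ act on $V(\la)$ fixing $v^+$. Monoidal automorphisms of the identity functor lie in $Z(G)$, and so act trivially on $V(\la)$. Hence, by Theorem~\ref{thm:formal} and \eqref{eq:e}, the operator $\gamma\cK$ acts on the isotypic component of type $E(\mu)$ as $q^{-(\mu\mid\mu+2\rho_K)}$ times an involution. This involution reduces to $\theta$ at $\hbar=0$, and its trace is constant.

For a class function $\chi$ on $\gamma G_{\mathrm{ad}}$, write $\chi(\theta y)=\sum_\nu m_\nu\nu(y)$ for $y\in T_K$. Put
\[
\Lambda(\chi)=\sum_\nu m_\nu\,d(\nu)\,\zeta^{-(\nu\mid\nu+2\rho_K)},
\]
where $d$ is the Weyl dimension polynomial of $K$. Weyl's formula for $K$ now gives
\begin{equation}\label{eq:trace}
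\Tr(\gamma\cK\mid W)=\Lambda(\chi_W)
\end{equation}
for $W=\overline{\Delta(\la)}$. Here $\chi_W$ is the class function determined by the traces of $\gamma$ on the weight spaces.

Both sides of \eqref{eq:trace} are additive in the $\gamma$-equivariant module $W$. They change sign with the action of $\gamma$, and vanish on a sum of two simple modules exchanged by $\gamma$. By unitriangularity, \eqref{eq:trace} holds for all equivariant $W$ with weights in the root lattice.

Take $W=V^{[1]}$ for a $\widetilde G$-module $V$. Since $\ell$ is odd, $\chi_W(x)=\Tr(x^\ell\mid V)$ and $\theta^\ell=\theta$. So $m_\nu$ is supported on $\ell Q'$. There the power of $\zeta$ in $\Lambda$ equals $1$, by \eqref{eq:ell} and \eqref{eq:half}. Therefore
\[
\Tr(s\mid V)=\sum_\nu m_\nu d(\nu)=\sum_\nu m_\nu=\Tr(\theta\mid V).
\]
Thus all class functions agree at $s$ and $\theta$. Since $\theta$ is semisimple, the lemma follows.
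\end{proof}

\begin{prop}\label{prop:simple}
Every nonzero $U_\zeta(\g)$-stable ideal $J$ of $\bar A_\Bbbk$ contains $1$.
\end{prop}
\begin{proof}
By Lemma~\ref{lm:monic}(3), the highest weight vectors of $\bar A_\Bbbk$ are the multiples of the $a_\la$, and $a_\la a_{\la'}=a_{\la+\la'}$. So $J$ contains some $a_\la$, and hence $a_{n\la}$ for all $n\geq1$.

For each $U$-lattice $V$, the algebra $A$ contains the matrix coefficients of the invariant form $\mathrm{ev}\circ(\cK_V\ot\Id)$. By naturality, $\bar A$ contains those for every quotient of $\bar V$, and in particular for the Frobenius pullbacks. The latter are the pullbacks of the functions $x\mapsto\varphi(x^{-1}sx)$, with $\varphi$ regular on $\widetilde G$. They form a subalgebra $A'\subset\bar A_\Bbbk$, the coordinate ring of the closure of the class of $s$.

Suppose that $1\notin J$. By Lemma~\ref{lm:frobenius}, the $G$-stable ideal $J\cap A'$ vanishes on the class of $\theta$. The stabilizer of $\theta$ in $G$ contains $K$ with finite index $m$. So the coordinate ring of this class contains the irreducible module of highest weight $m\la$. Therefore $A'$ contains a highest weight vector of weight $\ell m\la$ that is not in $J$. This contradicts $a_{\ell m\la}\in J$.
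\end{proof}

\subsection{The recognition theorem}

\begin{assu}\label{ass}
For all words $\bi,\bj$, let $\cB(\bi,\bj)$ be a finitely generated $\cR$-module that spans $\Hom_B(V_\bi,V_\bj)_\KK$. We require the following.
\begin{enumerate}
\item The family $\cB$ contains $\cQ$, and is closed under composition and under $f\mapsto f\ot\Id$.
\item If $f\in\cB(\bi,\emptyset)$ and $f'\in\cB(\bj,\emptyset)$ are primitive, then so is $f\ot f'$.
\item The family $\cB$ contains $\cK_{V_i}:V_i\to\gamma^*V_i\cong V_{\gamma i}$ for every $i$.
\end{enumerate}
\end{assu}

\begin{thm}\label{thm:recognition}
Under Assumption~\ref{ass}, we have $\cB=\cQ^\imath$.
\end{thm}
\begin{proof}
By duality it suffices to treat $\bj=\emptyset$. Let $\val f$ be the least valuation of the coordinates of $f$ in a basis of $\cB(\bi,\emptyset)$.

\noindent\textbf{Step 1.} We show that $\cQ^\imath\subset\cB$. Since $2\la_j=\la_j-\Theta\la_j$, every spherical weight can be written as
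\[
\la=\sum_j\varepsilon_j\la_j+\sum_in_i(\om_i-\Theta\om_i),\qquad\varepsilon_j\in\{0,1\},\quad n_i\geq0.
\]
Choose $p_\la$ as the corresponding tensor product of the forms in Lemma~\ref{lm:monic}(1) and (2). The forms of the second kind lie in $\cB$, by conditions (1) and (3). So there is a constant $D$ with $\val p_\la\geq-D$ for all $\la$.

By Lemma~\ref{lm:monic}(3), $\val f\geq-D$ for all $\bi$ and all $f\in\cQ^\imath(\bi,\emptyset)$. Condition (2) then gives $n\val f=\val f^{\ot n}\geq-D$ for all $n$. Hence $\val f\geq0$.

\noindent\textbf{Step 2.} Suppose that the inclusion is strict. Consider the forms $f\in\cQ^\imath(\bi,\emptyset)$ that lie in $\m\cB$. Let $J\subset\bar A_\Bbbk$ be spanned by the matrix coefficients of their reductions. By Step~1, $J$ is a stable ideal, and it is nonzero by assumption. So $1\in J$ by Proposition~\ref{prop:simple}.

Choose such forms $f_1,\dots,f_n$ whose matrix coefficients span a module containing $1$. Since $\St\ot\St$ is projective, its evaluation map to $\Bbbk\cdot1$ lifts along these matrix coefficient maps. By Lemma~\ref{lm:standard}(2), there are $g_k\in\cQ$ with
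\[
\mathrm{ev}_\St-\sum_kf_kg_k\in\m\cQ^\imath.
\]
Thus $\mathrm{ev}_\St\in\m\cB$. By the zigzag identity, the nonzero idempotent defining $\St$ lies in $\m\cB$, which is impossible.
\end{proof}

\section{Equivalence between $\cO^\theta$ and the $\imath$quantum group category}\label{sec:main}

We first apply Theorem~\ref{thm:recognition} to the affine form, which gives the equivalence on tilting modules. We then extend it to the abelian categories.

\subsection{Tilting modules}

\begin{prop}\label{prop:equal}
We have $\cA^\imath=\cQ^\imath$.
\end{prop}
\begin{proof}
Conditions (1) and (2) of Assumption~\ref{ass} follow from Proposition~\ref{prop:untwisted} and Lemma~\ref{lm:primitive}(2).

For (3), Proposition~\ref{prop:lattices} shows that the twisted braiding \eqref{eq:braidings} gives an invertible morphism $e_i\in\cA^\imath(i,\gamma i)$. By its bottom-degree formula and Theorem~\ref{thm:formal}, $\cK_{V_i}=b_ie_i$ for some $b_i\in\KK^\times$. By (K2), the operator $\cK$ on $V_i^{\ot m}$ is $b_i^m$ times an invertible morphism of $\cA^\imath$.

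Choose $m>0$ and a primitive $f:V_i^{\ot m}\to V_\emptyset$ in $\cQ$. Naturality gives $\gamma^*(f)\circ\cK=f$. Both $f$ and $\gamma^*(f)$ are primitive in $\cA^\imath$, by Lemma~\ref{lm:primitive}(1). So $b_i$ is a unit, and Theorem~\ref{thm:recognition} applies.
\end{proof}

Let $\mathcal T_R$ be the category of direct summands of finite sums of the $V_\bi$, with the $B$-linear maps of lattices as morphisms. Let $\mathcal T$ be its reduction modulo $t$. The forgetful functor $\varpi$ from $\mathcal T$ to vector spaces is faithful, since the morphism spaces of $\mathcal T_R$ are saturated.

By Proposition~\ref{prop:tilting}(3), the product of lattices makes $\mathrm{Tilt}(\cO^\theta)$ a module category over $\mathrm{Tilt}(\cO)$. This is the fusion product in Theorem~A.

\begin{coro}\label{coro:tilting}
There are a braided equivalence $\mathrm{Tilt}(\cO)\simeq\mathrm{Tilt}(\Rep_\zeta(G))$ and a compatible module equivalence $\mathrm{Tilt}(\cO^\theta)\simeq\mathcal T$. A tilting module with Weyl multiplicities $m_\mu$ corresponds to the reduction of a lattice in $\bigoplus E^\imath(\mu)^{\oplus m_\mu}$.
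\end{coro}
\begin{proof}
Over $\Bbbk$, reduce Propositions~\ref{prop:untwisted} and~\ref{prop:equal} modulo $\m$ and pass to direct summands.

These equivalences are given by countably many invertible matrices, which satisfy polynomial identities over $\C$. The entries of the matrices and their inverses generate a $\C$-algebra of countable dimension. It has a homomorphism to $\C$, and this gives the equivalences over $\C$. Ranks of idempotents are traces, so the correspondence of objects is unchanged.
\end{proof}

\subsection{The main theorem and consequences}
We use the following theorem of Fiebig \cite{Fie06}. Consider two noncritical blocks of categories $\cO$ over symmetrizable Kac--Moody algebras, each containing an antidominant weight. Suppose that an isomorphism of their integral Coxeter systems matches the stabilizers of these weights, and that the stabilizers are finite. Then the blocks are equivalent, compatibly with the labels of the Verma modules.

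\begin{lm}\label{lm:fiebig}
There is an equivalence of highest weight categories $\Rep_\zeta(K)\simeq\cO^\theta$ that preserves the labels in $P_K^+$.
\end{lm}
\begin{proof}
Grade each module by its generalized $L(0)$-eigenvalues. This realizes $\cO^\theta$ as the Serre subcategory generated by the simple modules with labels in $P_K^+$, inside a sum of blocks of negative level. By Lemma~\ref{lm:roots} and Fiebig's theorem, these blocks are equivalent to the corresponding blocks for the affine Lie algebra of $[\kk,\kk]$. The central character of $\kk$ only indexes the blocks.

The equivalence with $\Rep_\zeta(K)$ is then the theorem of Kazhdan and Lusztig \cite{KL,Lus94}. For our $\ell$ it also follows from the untwisted part of Corollary~\ref{coro:tilting} for $[\kk,\kk]$. Indeed, Ringel duality recovers a highest weight category from its tilting modules and the order on their labels \cite{BrS24}.
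\end{proof}

\begin{thm}\label{thm:main}
Assume \eqref{eq:ell}. The equivalence $\mathrm{Tilt}(\cO^\theta)\simeq\mathcal T$ extends to an equivalence of abelian categories
\[
F:\cO^\theta\xrightarrow{\simeq}\Rep^\imath_\zeta.
\]
The image of the Weyl module of weight $\mu$ has the same composition factors as the reduction of a lattice in $E^\imath(\mu)$. The composite $\Rep_\zeta(K)\to\Rep^\imath_\zeta$ preserves dimensions.
\end{thm}
\begin{proof}
Regard $\varpi$ as a functor on $\mathrm{Tilt}(\cO^\theta)$. Let $S\in\mathrm{Tilt}(\cO)$ correspond to $\St$. It is self-dual, and $\varpi(T\bt S)=\varpi(T)\ot\St$.

\noindent\textbf{Step 1.} We show that $T\bt S$ is projective for every tilting module $T$. By Lemmas~\ref{lm:standard}(3) and~\ref{lm:fiebig}, $\cO^\theta$ has enough projectives, and they are injective and tilting. Characters of indecomposable tilting modules are linearly independent. So a tilting module is projective exactly when its character in $\Rep_\zeta(K)$ is divisible by the Steinberg character of $K$. The character of $T\bt S$ is a multiple of the restriction to $T_K$ of
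\[
\ch\St=\prod_{\al>0}\frac{e^{\ell\al/2}-e^{-\ell\al/2}}{e^{\al/2}-e^{-\al/2}}.
\]
The positive roots of $\kk$ are restrictions of distinct positive roots of $\g$, so the divisibility holds.

\noindent\textbf{Step 2.} We extend $\varpi$ to an exact faithful functor. Let $\varpi'$ be the right exact extension of its restriction to projectives. For $P$ projective we have $\Hom(P,T\bt S)=\Hom(P\bt S,T)$. By Step~1, $-\bt S$ therefore preserves exactness in each degree of a complex of tilting modules.

Apply this functor to a projective resolution $P_\bullet\to T\to0$ of a tilting module. The result is an exact complex of projectives that is bounded on the right, so it is contractible. Hence $\varpi(P_\bullet)\to\varpi(T)\to0$ is exact. Thus $\varpi'(T)=\varpi(T)$, and $T$ is acyclic for $\varpi'$.

Any $N\in\cO^\theta$ is quasi-isomorphic to a bounded complex $T^\bullet$ of tilting modules. Then $T^\bullet\bt S$ is a bounded complex of projective-injective modules that is exact outside degree $0$, so it splits. It follows that $L\varpi'(N)=\varpi(T^\bullet)$ is concentrated in degree $0$. Hence $\varpi'$ is exact.

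Every simple module is the image of a nonzero map between projectives, and $\varpi$ is faithful. So $\varpi'$ is faithful. By Tannaka reconstruction \cite[Section~1.10]{EGNO}, it identifies $\cO^\theta$ with the finite-dimensional comodules over $\operatorname{Coend}(\varpi')$.

\noindent\textbf{Step 3.} We identify this coalgebra. For each simple $L$, choose a basis of $\varpi'(L)$ and lift it to the projective cover. This gives a family of projectives $P_a$ with vectors in $\varpi(P_a)$. The induced map $\bigoplus_a\Hom(P_a,-)\to\varpi'$ is an isomorphism on simple modules, and hence on all modules.

Lift the $P_a$ and the vectors to $\mathcal T_R$. By Nakayama's lemma, the forgetful functor $\varpi_R$ on $\mathcal T_R$ is $\bigoplus_a\Hom(P_a,-)$. By Yoneda's lemma,
\[
\operatorname{Coend}(\varpi_R)=\bigoplus_a\varpi_R(P_a)^*.
\]
This is a free $R$-module, and its reduction is $\operatorname{Coend}(\varpi')$.

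Taking matrix coefficients maps it onto $O_R^\imath$, because every $U$-lattice is a quotient of a sum of the $V_\bi$. This map is bijective over $\F$, since there the $B$-modules $V_\bi$ are semisimple. So it is an isomorphism, and we obtain $F$.

The statement on composition factors follows from Corollary~\ref{coro:tilting}, by inverting the unitriangular matrix of Weyl multiplicities of tilting modules. Since $\dim E^\imath(\mu)=\dim E(\mu)$, dimensions are preserved.
\end{proof}

Let $L^K(\mu)$ be the simple objects of $\Rep_\zeta(K)$, and let $L^\imath(\mu)$ be their images. Let $P_{y,w}$ be the Kazhdan--Lusztig polynomials of the affine Weyl group of $K$, which acts on $P_K$ by the $\ell$-dilated dot action.

\begin{coro}\label{coro:lusztig}
Assume \eqref{eq:ell}.
\begin{enumerate}
\item The category $\Rep^\imath_\zeta$ is a highest weight category with simple objects $L^\imath(\mu)$ for $\mu\in P_K^+$, and $\dim L^\imath(\mu)=\dim L^K(\mu)$.
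\item Write $\mu=w\cdot\mu_0$, with $\mu_0$ in the closed antidominant alcove and $w$ of minimal length. In the Grothendieck group,
\[
[L^\imath(\mu)]=\sum_{y\leq w,\ y\cdot\mu_0\in P_K^+}(-1)^{l(w)-l(y)}P_{y,w}(1)\,\bigl[\overline{E^\imath(y\cdot\mu_0)}\bigr].
\]
\item Tilting modules of $U_\zeta(\g)$ restrict to tilting modules. For $V\in\Rep_\zeta(G)$, the multiplicity of $L^\imath(\mu)$ in $V$ is the coefficient of $\ch L^K(\mu)$ in $\ch V|_{T_K}$.
\end{enumerate}
\end{coro}
\begin{proof}
Parts (1) and (2) follow from Theorem~\ref{thm:main} and Lusztig's formula for $\Rep_\zeta(K)$ \cite{KL,KT}. The first claim in (3) follows from Corollary~\ref{coro:tilting}. The second holds for Weyl modules by Theorems~\ref{thm:formal} and~\ref{thm:main}, and both sides are additive in $V$.
\end{proof}

\begin{remark}
Some parity condition is necessary. For $(\mathfrak{sl}_2,\mathfrak{so}_2)$ at a negative even integral shifted level, $\cO^\theta$ has blocks with several simple objects. On the other hand, $B$ is commutative, so each block of $\Rep^\imath_\zeta$ has only one.

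The bound $\ell>h+12$ ensures that products of two fundamental modules are semisimple, and we do not expect it to be sharp. We have not treated smaller $\ell$, or nonstandard parameters in the Hermitian case.
\end{remark}

\end{document}
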